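\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,times}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ideals}{\mathbb{A}}
\newcommand{\mcg}{\mathcal{M}}
\newcommand{\cob}{\mathcal{C}}
\newcommand{\Hcob}{\mathcal{H}}
\newcommand{\Det}{\mathsf{D}}
\newcommand{\Sig}{\mathsf{S}}
\newcommand{\Lie}{\mathfrak{L}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\tr}{\operatorname{tr}}
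\newcommand{\ad}{\operatorname{ad}}
\newcommand{\sign}{\operatorname{sign}}

\title[Free abelian quotients of the group of homology cobordisms]
{Free abelian quotients of the group\\ of homology cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the group of homology cobordisms of any compact oriented surface with positive first Betti number maps onto a free abelian group of infinite rank. Cha, Friedl and Kim proved this for surfaces with at least two boundary components. For one boundary component, Massuyeau and Sakasai showed that the rational abelianization is non-zero, and they asked whether it is detected by a map which they derived from Morita's traces. We show that their map has an infinite-dimensional kernel in every genus other than two. Our invariants are determinants of the action on the homology of finite nilpotent covers and, for the torus, signature defects. They also give infinitely many independent classes in the higher rational homology of the group.
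\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Sigma=\Sigma_{g,n}$ be the compact connected oriented surface with genus $g$ and $n$ boundary circles. A \emph{homology cobordism} of $\Sigma$ is a compact oriented $3$-manifold $M$, with an identification of $\partial M$ with $\partial(\Sigma\times[0,1])$, such that the top and bottom embeddings $m_+,m_-:\Sigma\to M$ are integral homology equivalences. Under stacking, these objects form a monoid $\cob=\cob(\Sigma)$. Garoufalidis and Levine \cite{gl} divided it by the relation of $4$-dimensional homology cobordism and obtained a group $\Hcob=\Hcob(\Sigma)$, which contains the mapping class group $\mcg$ of $\Sigma$. The $4$-manifolds may be taken smooth or topological, and our proofs apply to both versions of $\Hcob$.

The group $\mcg$ is perfect for $g\geq3$, and the same was once expected of $\Hcob$. Using Reidemeister torsion, Cha, Friedl and Kim \cite{cfk} proved instead that $H_1(\Hcob;\Z)$ has a direct summand $(\Z/2\Z)^\infty$ whenever $b_1(\Sigma)>0$, and a direct summand $\Z^\infty$ when $n\geq2$. Their integer-valued invariants measure the asymmetry of a torsion polynomial. For $n\leq1$ this asymmetry is cancelled by the action of $-1\in\Sp(2g;\Z)$. Sakasai \cite{sakasai} showed that, for the same reason, the determinant of the Magnus representation becomes trivial when it is turned into a homomorphism on $\Hcob(\Sigma_{g,1})$. Abelian quotients of infinite rank were found for \emph{subgroups} of $\Hcob(\Sigma_{g,1})$: by Morita \cite{morita_GD} for the analogue of the Torelli group, and by Song \cite{song} for the intersection of the Johnson filtration.

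Massuyeau and Sakasai \cite{ms} then proved that $H_1(\Hcob;\Q)\neq0$ for $n=1$ and every $g\geq1$. Building on Morita's traces, they defined a linear map
\begin{equation}\label{eq:Phi}
\Phi: H_1(\Hcob;\Q)\longrightarrow \widehat{H_1}(\widehat{\h}^+)_{\Sp}
\end{equation}
to the symplectic coinvariants of the abelianized Lie algebra of symplectic derivations. From it they extracted finitely many homomorphisms $\Hcob\to\Q$ in genus $1$, and one homomorphism in each genus $g\geq2$, the latter relying on computer calculations. To go further along this route in the stable range, one needs new top-degree cohomology classes of outer automorphism groups of free groups. They left open whether $\Phi$ is injective \cite[\S8.5]{ms}. To our knowledge, it has also remained open whether $H_1(\Hcob;\Q)$ is infinite-dimensional when $n\leq1$.

In this paper we settle the second question for all surfaces. We prove that \emph{if $b_1(\Sigma)>0$, then there is an epimorphism}
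$$
\Hcob(\Sigma)\longrightarrow\Z^\infty
$$
\emph{which is trivial on the mapping class group} (Theorem \ref{thm:main}). The new cases are the closed surfaces and the surfaces with one boundary component, in every genus $g\geq1$. We also answer the first question in all genera but one: \emph{the kernel of $\Phi$ is infinite-dimensional for $g\neq2$} (Theorem \ref{thm:kernel}). Finally, \emph{$H_j(\Hcob(\Sigma_{g,1});\Q)$ is infinite-dimensional for $1\leq j\leq2g-1$, and for all $j\geq1$ in genus one and in the limit $g\to\infty$} (Theorem \ref{thm:higher}).

The main construction replaces the abelian cover used in \cite{cfk,sakasai} by a finite nilpotent cover $\widetilde\Sigma\to\Sigma$ having a central deck transformation $z$, of odd prime order, which \emph{no} homology cobordism can move. The group $\Hcob$ then acts on each eigenspace of $z$ in $H_1(\widetilde\Sigma)$, and we take the determinant. For a mapping class this determinant is a unit in a cyclotomic field. For a general homology cobordism it has a non-trivial prime factorization, which a surgery formula allows us to compute. The closed torus has no suitable cover, and there we use signature defects.

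The ingredients have precedents. The action of $\mcg$ on the homology of finite covers is studied in \cite{looijenga,gllm}, and Heisenberg covers in \cite{bps}. Covers of prime-power degree are a standard source of homology cobordism invariants \cite{levine_eta,cha,song}. Our surgery formula is an analogue of the relation between determinants and torsion in \cite{klw,sakasai}, and the idea of exploiting the asymmetry of torsion is due to \cite{cfk}. Signature defects of homology cylinders appear in \cite{chh,song}, where they give quasimorphisms, or homomorphisms on subgroups.\\

\noindent{\bf Organization of the paper.}
Section \ref{sec:quotients} constructs the covers and Section \ref{sec:det} defines the determinant homomorphism. In Section \ref{sec:surgery} we evaluate it on surgeries along knots. Section \ref{sec:torus} deals with the torus. Section \ref{sec:Phi} proves a vanishing result for $\Phi$. The main theorems are stated and proved in Section \ref{sec:abelian}, and Appendix \ref{sec:arith} contains an elementary arithmetic lemma.\\

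\noindent{\bf Notation and conventions.}
We write $\Z^\infty$ for the direct sum of countably many copies of $\Z$, and $I:=[0,1]$. We set $\pi:=\pi_1(\Sigma)$, $H:=H_1(\Sigma;\Z)$ and $H_\Q:=H\otimes\Q$. The lower central series of $\pi$ is $\pi=\Gamma_1\pi\supset\Gamma_2\pi\supset\cdots$. Both the intersection form of $H$ and the dual bivector are denoted by $\omega$. The letter $\ell$ stands for an odd prime, $\zeta\in\mathbb{C}$ is a primitive $\ell$-th root of unity, and $\K:=\Q(\zeta)$. The group $\Ideals$ of non-zero fractional ideals of $\K$ is free abelian on the prime ideals. If an element $z$ of order $\ell$ acts on an abelian group $X$, then $X^\zeta$ is its $\zeta$-eigenspace in $X\otimes\K$. Note that $\Hcob$ is countable.

\section{Marked quotients of surface groups}\label{sec:quotients}

In this section $g\geq1$ and $n\in\{0,1\}$. A \emph{marked quotient} of $\pi$ is a pair $(Q,z)$, where $Q=\pi/N$ is a finite $\ell$-group and $z\in Q$ is central of order $\ell$, satisfying the following condition:
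\begin{quote}
for some $k$ with $\Gamma_{k+1}\pi\subset N$, every automorphism of $\pi/\Gamma_{k+1}\pi$ that preserves $\omega$ on $H$ descends to an automorphism of $Q$ fixing $z$.
\end{quote}
We construct such a pair for every surface except the closed torus.

\subsection{The bordered case}
Assume that $n=1$. Let $Q$ be the set $(H/\ell H)\times\F_\ell$ with the law
$$
(u,s)(v,t):=\big(u+v,\ s+t+\tfrac12\omega(u,v)\big),
$$
and let $z:=(0,1)$. Choose a basis of the free group $\pi$ and send each basis element $\gamma$ to $([\gamma],0)$. We call the result the \emph{Heisenberg quotient}.

\begin{lemma}\label{lem:heis}
The Heisenberg quotient is a marked quotient. A simple closed curve bounding a subsurface of genus $i$ is mapped to $z^{\pm i}$.
\end{lemma}

\begin{proof}
The group $Q$ has class $2$ and exponent $\ell$, and the commutator of $(u,s)$ and $(v,t)$ is $z^{\omega(u,v)}$. This gives the surjectivity of $\pi\to Q$ and the second assertion. The kernel $N$ contains $\Gamma_3\pi$, all $\ell$-th powers, and the kernel of
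$\omega:\Gamma_2\pi/\Gamma_3\pi=\wedge^2H\to\F_\ell$.
The quotient of $\pi$ by these elements has order at most $\ell^{2g+1}=|Q|$, so they generate $N$. An automorphism of $\pi/\Gamma_3\pi$ preserving $\omega$ preserves this generating set, and it acts trivially on the quotient $\F_\ell=\langle z\rangle$ of $\wedge^2H$.
\end{proof}

\subsection{The closed case}
Assume that $n=0$ and $g\geq2$. Let $a_1,b_1,\dots,a_g,b_g$ be a symplectic basis of $H$. We use the following results of Labute \cite{labute67,labute70}. The groups $\Gamma_k\pi/\Gamma_{k+1}\pi$ are torsion-free. The graded Lie algebra $\p:=\bigoplus_k(\Gamma_k\pi/\Gamma_{k+1}\pi)\otimes\Q$ is the free Lie algebra on $H_\Q$ modulo $\sum_i[a_i,b_i]$. Its enveloping algebra $U$ admits the free resolution
\begin{equation}\label{eq:resolution}
0\longrightarrow U\longrightarrow H_\Q\otimes U\longrightarrow U\longrightarrow\Q\longrightarrow0,
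\end{equation}
whose first map is $u\mapsto\sum_i(a_i\otimes b_iu-b_i\otimes a_iu)$.

The symplectic invariants of $\p$ have been computed in low degrees, see \cite[\S6.2]{morita_survey} and \cite{mss}. We need only one of them, and give a direct argument for it.

\begin{lemma}\label{lem:invariant}
The group $\Gamma_6\pi/\Gamma_7\pi$ has a non-zero $\Sp(H)$-invariant element.
\end{lemma}

\begin{proof}
Denote the symplectic basis by $e_1,\dots,e_{2g}$ and define $J\in\Sp(H)$ by $Ja_i=b_i$ and $Jb_i=-a_i$. The tensor $\sum_ie_i\otimes Je_i$ is invariant and skew-symmetric. Hence so is
$$
\beta:=\sum_{i,j,k}[e_i,[e_j,e_k]]\otimes[Je_i,[Je_j,Je_k]]\ \in\p_3\otimes\p_3 .
$$
Since $\p$ maps onto the free Lie algebra on $a_1,\dots,a_g$, there is a non-zero linear form $\phi$ on $\p_3$. The value of $\phi\otimes(\phi\circ J^{-1})$ on $\beta$ is $\sum\phi([e_i,[e_j,e_k]])^2>0$. So $\beta\neq0$, and it suffices to show that the bracket $\wedge^2\p_3\to\p_6$ is injective.

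Let $\mathfrak n:=\p_{\geq2}$. By Shapiro's lemma and \eqref{eq:resolution}, $H_2(\mathfrak n)$ is the kernel of
$$
S(H_\Q)\longrightarrow H_\Q\otimes S(H_\Q),\quad f\longmapsto\sum_i(a_i\otimes b_if-b_i\otimes a_if),
$$
where $S(H_\Q)$ is the symmetric algebra. This kernel is zero. In degree $6$, the Chevalley--Eilenberg complex of $\mathfrak n$ therefore gives an exact sequence
$$
\wedge^3\p_2\longrightarrow(\p_2\otimes\p_4)\oplus\wedge^2\p_3\longrightarrow\p_6 .
$$
The first map lands in $\p_2\otimes\p_4$, so the second is injective on $\wedge^2\p_3$.
\end{proof}

\begin{proposition}\label{prop:closed}
The fundamental group of a closed surface of genus $g\geq2$ has a marked quotient.
\end{proposition}

\begin{proof}
Let $G:=\pi/\Gamma_7\pi$ and let $w\in G$ be given by Lemma \ref{lem:invariant}. It is central. An automorphism of $G$ acts on $\Gamma_6\pi/\Gamma_7\pi$ through its action on $H$, so it fixes $w$ if it preserves $\omega$. Being finitely generated, torsion-free and nilpotent, $G$ is residually a finite $\ell$-group \cite{gruenberg}. Hence, for $e$ large, $w$ survives in the quotient $Q$ of $G$ by all $\ell^e$-th powers. This is a characteristic quotient and a finite $\ell$-group. Take for $z$ a power of the image of $w$ having order $\ell$.
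\end{proof}

\subsection{Admissible subsurfaces}
Let $(Q,z)$ be a marked quotient and let $\widetilde\Sigma\to\Sigma$ be the associated regular cover. Let $S\subset\Sigma$ be a connected subsurface such that $z$ lies in the image of $\pi_1(S)$, and let $\widetilde S$ be a component of its preimage. Then $z$ preserves $\widetilde S$, and it extends radially to the closed surface $\overline S$ obtained by capping $\widetilde S$ with disks. We call $S$ \emph{admissible} if $z$ acts non-trivially on $H_1(\overline S;\Q)$.

\begin{lemma}\label{lem:admissible}
The subsurface $S$ is admissible in each of the following cases:
\begin{enumerate}
\item[(a)] $n=0$, $g\geq2$ and $S=\Sigma$;
\item[(b)] $n=1$, $Q$ is the Heisenberg quotient and $S$ is a one-holed torus;
\item[(c)] $n=1$, $Q$ is the Heisenberg quotient and $S$ is a pair of pants whose boundary curves bound subsurfaces of genera $g_1$, $g_2$ and $g_1+g_2$, all three prime to $\ell$.
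\end{enumerate}
\end{lemma}

\begin{proof}
In each case $z$ lies in the image of $\pi_1(S)$, by Lemma \ref{lem:heis} for (b) and (c). The fixed points of $z$ on $\overline S$ are centers of disks and have index $1$. If $z$ acted trivially on homology, their number would be $\chi(\overline S)$ by the Lefschetz formula. In case (a) we have $\chi(\overline S)<0$. In case (b), $\widetilde S\to S$ has degree $\ell^3$ and $\widetilde S$ has $\ell^2$ boundary components, so $\chi(\overline S)=\ell^2-\ell^3<0$. In case (c) the degree is $\ell$ and $\widetilde S$ has three boundary components, so $\chi(\overline S)=3-\ell$, whereas $z$ has three fixed points.
\end{proof}

\section{The determinant homomorphism}\label{sec:det}

We keep the assumptions $g\geq1$ and $n\leq1$, and we fix a marked quotient $(Q,z)$.

\subsection{Covers of homology cobordisms}
The following fact is well known, see for instance \cite{levine_eta,cha}.

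\begin{lemma}\label{lem:pcover}
Let $Y\subset X$ be compact manifolds with $H_*(X,Y;\Z)=0$. Let $\widetilde X\to X$ be a regular cover whose group $G$ has prime-power order, and let $\widetilde Y$ be the preimage of $Y$. Then $H_*(\widetilde X,\widetilde Y;\Q)=0$.
\end{lemma}

\begin{proof}
Let $p$ be the prime. The $G$-module $\F_p[G]$ has a finite filtration with trivial quotients. Hence $H_*(\widetilde X,\widetilde Y;\F_p)=H_*(X,Y;\F_p[G])=0$. As the integral homology is finitely generated, it is finite.
\end{proof}

Let $M\in\cob$. By Stallings' theorem \cite{stallings}, each of $m_+$ and $m_-$ induces an isomorphism
$$
\pi/\Gamma_{k+1}\pi\stackrel{\simeq}{\longrightarrow}\pi_1(M)/\Gamma_{k+1}\pi_1(M)
$$
for every $k$, once the base points are joined by a path. The two isomorphisms differ by an automorphism of $\pi/\Gamma_{k+1}\pi$ that preserves $\omega$ on $H$ \cite{gl,cfk}. So the two resulting epimorphisms $\pi_1(M)\to Q$ differ by an automorphism of $Q$ fixing $z$. They define one and the same regular cover $\widetilde M\to M$, with a distinguished central deck transformation $z$. Since $Q$ is nilpotent, $\widetilde M$ is the only regular $Q$-cover of $M$ that extends $\widetilde\Sigma$ along $m_-$.

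The maps $m_\pm$ lift to $z$-equivariant embeddings $\widetilde m_\pm:\widetilde\Sigma\to\widetilde M$, each of which is unique up to a deck transformation of $\widetilde\Sigma$. They are rational homology equivalences by Lemma \ref{lem:pcover}. Thus
$$
r(M):=(\widetilde m_{-,*})^{-1}\circ\widetilde m_{+,*}
$$
is an automorphism of $H_1(\widetilde\Sigma;\Q)$ commuting with $z$. We define $\Det(M)\in\Ideals$ to be the principal ideal generated by
$$
\det\big(r(M):H_1(\widetilde\Sigma)^\zeta\longrightarrow H_1(\widetilde\Sigma)^\zeta\big)\in\K^\times .
$$

\begin{proposition}\label{prop:D}
The map $\Det$ is a well-defined group homomorphism $\Hcob\to\Ideals$, and it is trivial on $\mcg$.
\end{proposition}

\begin{proof}
An automorphism of a finitely generated abelian group $X$ that commutes with $z$ has a unit of $\Z[\zeta]$ as its determinant on $X^\zeta$. Indeed its eigenvalues and their inverses are algebraic integers. Applied to deck transformations, this shows that $\Det(M)$ does not depend on the lifts. Applied to lifts of homeomorphisms, it shows that $\Det$ is trivial on $\mcg$.

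The inclusions of $M$ and $M'$ into their product are homology equivalences. So the cover of the product restricts to $\widetilde M$ and $\widetilde M'$, with the same $z$. If the lifts are chosen to agree on the gluing surface, the automorphism $r$ of the product is the composite of $r(M)$ and $r(M')$. Hence $\Det$ is multiplicative.

Let $W$ be a $4$-dimensional homology cobordism between $M$ and $M'$. Stallings' theorem also applies to $W$, and gives a cover $\widetilde W$ which restricts to $\widetilde M$ and $\widetilde M'$. Choose the lifts of $m_\pm$ and $m'_\pm$ to agree in $\widetilde W$. By Lemma \ref{lem:pcover}, both $r(M)$ and $r(M')$ equal the automorphism obtained by passing through $H_1(\widetilde W;\Q)$.
\end{proof}

\subsection{Stabilization}
Let $\Sigma=\Sigma_{g,1}$ be embedded in $\Sigma'=\Sigma_{g+1,1}$. Extending by a product cobordism gives a homomorphism $\Hcob(\Sigma)\to\Hcob(\Sigma')$, which we write $M\mapsto M'$.

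\begin{proposition}\label{prop:stab}
For the Heisenberg quotients, we have $\Det(M')=\Det(M)^{\ell^2}$.
\end{proposition}

\begin{proof}
The Heisenberg quotient of $\Sigma$ has index $\ell^2$ in that of $\Sigma'$, with the same $z$. So the preimage $X$ of $\Sigma$ in $\widetilde{\Sigma'}$ consists of $\ell^2$ copies of $\widetilde\Sigma$, and the preimage of $M$ in $\widetilde{M'}$ consists of $\ell^2$ copies of $\widetilde M$. The lifts of $m'_\pm$ define an automorphism of the rational long exact sequence of the pair $(\widetilde{\Sigma'},X)$. On the relative groups and on the groups $H_0$, it comes from an integral automorphism, by excision for the former. These terms contribute only units. Therefore $\Det(M')$ is generated by the determinant on $H_1(X)^\zeta$. There the automorphism permutes $\ell^2$ blocks, and each block is $r(M)$ for some choice of lifts.
\end{proof}

\section{Surgery formulas}\label{sec:surgery}

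We now compute $\Det$ on cobordisms obtained by surgery along a knot in $\Sigma\times I$.

\subsection{Linking matrices}\label{subsec:linking}
Let $F$ be an oriented surface, and let $c,c'$ be disjoint oriented closed curves in $F\times I$. We denote by $\lk(c,c')$ the algebraic number of crossings at which $c$ passes over $c'$. Equivalently, it is the intersection number of $c'$ with a $2$-chain bounded by $c$ modulo $F\times\{0\}$. We choose signs so that $\lk$ is the usual linking number for curves in a ball, and so that $\lk(c,c')$ is the intersection number $c\cdot c'$ in $F$ when $c$ lies entirely above $c'$. A crossing change adds the same sign to $\lk(c,c')$ and $\lk(c',c)$. Consequently
\begin{equation}\label{eq:lk}
\lk(c,c')-\lk(c',c)=c\cdot c'.
\end{equation}

In this subsection $\Sigma$ is any compact connected oriented surface, and $\widetilde\Sigma\to\Sigma$ is any connected regular cover whose group $Q$ has prime-power order. Let $K\subset\Sigma\times I$ be an oriented knot which lifts to a closed curve $K_1\subset\widetilde\Sigma\times I$. We always frame $K$ by the longitude $\lambda$ with $\lk(\lambda,K)=1$, and we denote by $M_K$ the result of surgery along $K$.

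For $q\in Q$ let $K_q:=qK_1$, with lifted longitude $\lambda_q$. Let $x\in H_1(\widetilde\Sigma;\Z)$ be the class of $K_1$. We define $Q$-equivariant maps
\begin{align*}
B=B_K&:\Z[Q]\to\Z[Q], & B(q)&:=\textstyle\sum_{q'}\lk(\lambda_q,K_{q'})\,q',\\
a&:\Z[Q]\to H_1(\widetilde\Sigma;\Z), & a(q)&:=qx,\\
b&:H_1(\widetilde\Sigma;\Z)\to\Z[Q], & b(y)&:=\textstyle\sum_q(y\cdot qx)\,q .
\end{align*}
The coefficients of $B(q)$ add up to $\lk(\lambda,K)=1$. If $B^t$ denotes the transpose of $B$ in the basis $Q$, then \eqref{eq:lk} reads
\begin{equation}\label{eq:skew}
B-B^t=b\,a .
\end{equation}

\begin{lemma}\label{lem:surgery}
The manifold $M_K$ is a homology cobordism, and $B$ is invertible over $\Q$. Let $\widetilde M_K$ be the cover of $M_K$ obtained by surgery along all the $K_q$. Then $(\widetilde m_{-,*})^{-1}\circ\widetilde m_{+,*}=\operatorname{id}-aB^{-1}b$ on $H_1(\widetilde\Sigma;\Q)$.
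\end{lemma}

\begin{proof}
Let $E$ be the exterior of $\bigcup_qK_q$. Since $H_*(\widetilde\Sigma\times I,\widetilde\Sigma\times\{0\})=0$, we have
$$
H_1(E;\Z)=H_1(\widetilde\Sigma;\Z)\oplus\Z[Q],
$$
where the first summand comes from $\widetilde\Sigma\times\{0\}$ and $q$ stands for the meridian of $K_q$. A curve $c\subset E$ has coordinates $\big([c],\sum_q\lk(c,K_q)q\big)$. Thus $\lambda_q=(a(q),B(q))$, and a class $y$ on the top surface has coordinates $(y,b(y))$. Surgery imposes the relations $a(u)+B(u)=0$ for all $u\in\Z[Q]$. In particular $H_1(\widetilde M_K,\widetilde\Sigma\times\{0\};\Z)$ is the cokernel of $B$.

For the trivial cover $B=1$, so $H_1(M_K,\Sigma\times\{0\};\Z)=0$. By duality the relative group $H_3$ is zero and the relative group $H_2$ is torsion-free. The latter vanishes because the Euler characteristic of the pair is zero. By duality again, $M_K$ is a homology cobordism.

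For a general cover, Lemma \ref{lem:pcover} now shows that $B$ is invertible over $\Q$. In $H_1(\widetilde M_K;\Q)$ we then have $b(y)=-aB^{-1}b(y)$, which gives the formula.
\end{proof}

The next lemma is the clasping construction which Levine used to realize Alexander polynomials \cite{levine_poly}.

\begin{lemma}\label{lem:clasp}
Let $S\subset\Sigma$ be a connected subsurface with $K\subset S\times I$. Let $\gamma$ be a loop in $S$ whose image $t\in Q$ is central and non-trivial. For every $m\in\Z$ there is a knot $K(m)\subset S\times I$, homotopic to $K$ and constructed from $K$ and $\gamma$ independently of the cover, such that
$$
B_{K(m)}=B_K+m\,(t+t^{-1}-2).
$$
\end{lemma}

\begin{proof}
Push a finger of $K$ along $\gamma$ until it returns to $K$, and make it clasp $K$ by a crossing change of sign $\epsilon$. Both signs are available, since the finger can be given a half-twist. In the cover, this performs one crossing change of sign $\epsilon$ between $K_q$ and $K_{tq}$ for each $q\in Q$. So the off-diagonal entries of $B$ change by those of $\epsilon(t+t^{-1})$. As the coefficients of $B(q)$ still add up to $1$, the diagonal entries change by $-2\epsilon$. Repeat $|m|$ times.
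\end{proof}

\subsection{The determinant of a surgery}
We return to a marked quotient $(Q,z)$. Let $B^\zeta$ be the restriction of $B$ to $\Z[Q]^\zeta$.

\begin{lemma}\label{lem:formula}
The ideal $\Det(M_K)$ is generated by $\overline{\det B^\zeta}\,/\det B^\zeta$.
\end{lemma}

\begin{proof}
The cover in Lemma \ref{lem:surgery} extends $\widetilde\Sigma$, so it is the one used to define $\Det$. All the maps involved commute with $z$. On the $\zeta$-eigenspaces, Sylvester's identity and \eqref{eq:skew} give
$$
\det(\operatorname{id}-aB^{-1}b)=\det(\operatorname{id}-B^{-1}ba)=\det(B^{-1}B^t).
$$
Since $B$ has real entries, $B^t$ is its adjoint for the standard Hermitian product. Both maps preserve $\Z[Q]^\zeta$, so the restriction of $B^t$ is the adjoint of $B^\zeta$.
\end{proof}

\begin{proposition}\label{prop:rank}
Let $S\subset\Sigma$ be an admissible subsurface. Then the elements $\Det(M_K)$, for knots $K\subset S\times I$, generate a subgroup of infinite rank in $\Ideals$.
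\end{proposition}

\begin{proof}
For $x,y\in H_1(\widetilde S;\Z)$ set
$$
h(x,y):=\sum_{j=0}^{\ell-1}\zeta^{-j}\,(z^jx\cdot y).
$$
We have $h(zx,y)=\zeta h(x,y)$ and $h(x,zy)=\zeta^{-1}h(x,y)$. We claim that $h(x,x)\neq0$ for some $x$. Otherwise $h(x,y)+h(y,x)=0$ for all $x,y$. Replacing $x$ by $zx$ gives $(\zeta-\zeta^{-1})h(x,y)=0$, so that $h=0$. The intersection form of $\overline S$ is non-degenerate, and $H_1(\widetilde S)$ maps onto $H_1(\overline S)$. So $\sum_j\zeta^{-j}z^j$ vanishes on $H_1(\overline S;\K)$, which means that $\zeta$ is not an eigenvalue of $z$. Neither are its Galois conjugates. Thus $z$ acts trivially, contrary to admissibility.

Take such an $x$, represent it by a loop in $\widetilde S$, and perturb the projection of this loop to a knot $K\subset S\times I$. By \eqref{eq:skew}, each diagonal entry of $z^j(B-B^t)$ equals $z^jx\cdot x$. The projector onto $\Z[Q]^\zeta$ is $\frac1\ell\sum_j\zeta^{-j}z^j$. Therefore
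$$
\tr B^\zeta-\overline{\tr B^\zeta}=\frac{|Q|}{\ell}\,h(x,x)\neq0 .
$$

Apply Lemma \ref{lem:clasp} with $t=z$. Set $\kappa:=2-\zeta-\zeta^{-1}$, a non-zero real number, and
$$
f(X):=\det(B^\zeta-\kappa X)\in\K[X].
$$
By Lemmas \ref{lem:surgery} and \ref{lem:formula}, $f(m)\neq0$ for all $m\in\Z$, and $\Det(M_{K(m)})$ is generated by $\overline f(m)/f(m)$. The leading coefficient of $f$ is real. The next one is a non-zero real multiple of $\tr B^\zeta$, so it is not real. Hence the rational function $\overline f/f$ is not constant, and Lemma \ref{lem:arith} applies.
\end{proof}

\begin{example}\label{ex:pants}
Let $\ell=3$, $n=1$ and $g\geq2$. Let $S$ be a pair of pants as in Lemma \ref{lem:admissible}\,(c), with $g_1=g_2=1$. Then $z$ acts on the homology of the torus $\overline S$ with order $3$, so there is an $x$ with $zx\cdot x=\pm1$. Let $K\subset S\times I$ be a corresponding knot. Lifts of $K$ over different components of the preimage of $S$ are unlinked. So $B$ is the multiplication by an element $c_0+c_1z+c_2z^2$, with $c_0+c_1+c_2=1$ and $c_1-c_2=\pm1$. After adding clasps we may assume that $B=z^{\pm1}$. Then
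$$
\Det(M_{K(m)})=\left(\frac{\overline\zeta-3m}{\zeta-3m}\right)^{\pm9^g}.
$$

For each prime $p\equiv1\pmod 3$, let $d_p:\Hcob\to\Z$ be the exponent in $\Det$ of a chosen prime ideal above $p$. The norm of $\zeta-y$ is $y^2+y+1$. If $y_0\in[1,p-2]$ is a root of this polynomial modulo $p$, then so are $y_0-p$ and $-1-y_0$, and one of these three integers has the form $y=3m$. For this $y$ we have $y^2+y+1<p^2$. Hence $d_p(M_{K(m)})=\pm9^g$, while $d_{p'}(M_{K(m)})=0$ for $p'>p$. So $d_7,d_{13},d_{19},\dots$ are linearly independent. \hfill$\blacksquare$
\end{example}

\section{Signature defects over the torus}\label{sec:torus}

In this section $\Sigma$ is the closed torus $\T$, and $d\geq2$ is a power of $2$. A \emph{homology cylinder} is an element of $\cob$ that acts trivially on $H$. Their classes form a normal subgroup $\mathcal{IH}$, and $\Hcob=\mathcal{IH}\rtimes\mcg$ because $\mcg=\operatorname{SL}(H)$.

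\subsection{Fillings}
Let $M$ be a homology cylinder. We write $\overline M:=(-M,m_-,m_+)$ for its inverse and $\widehat M$ for the closed $3$-manifold obtained by gluing $m_+(\T)$ to $m_-(\T)$. A \emph{filling} of $M$ is a compact connected oriented topological $4$-manifold $W$ with $\partial W=\widehat M$, together with a homomorphism $\phi:H_1(W;\Z)\to H$ which is the identity on the homology of $\T\subset\widehat M$. Fillings exist, since $H_1(\widehat M;\Z)\simeq H\oplus\Z$ and the oriented bordism group $\Omega_3(\T)$ is zero. Let $W_d$ be the cover of $W$ given by $\phi$ modulo $d$, and set
$$
\delta_d(W):=\sign(W_d)-d^2\sign(W).
$$

\begin{lemma}\label{lem:wall}
$(1)$ Let $X,Y,C$ be homology cylinders, let $W$ fill $XC$ and let $W'$ fill $\overline CY$. Then $W\cup_CW'$ fills $XY$, and $\delta_d(W\cup_CW')=\delta_d(W)+\delta_d(W')$.

\noindent$(2)$ If $W$ fills $\T\times I$, then $\delta_d(W)=0$.
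\end{lemma}

\begin{proof}
(1) The two homomorphisms to $H$ agree on $H_1(C;\Z)$, so they extend to the union. By Wall's theorem \cite{wall}, the signature is additive under this gluing up to a term which vanishes when the kernels of the maps from $H_1(\partial C;\Q)$ to the homology of $X$, $Y$ and $C$ coincide. They do coincide, because each is the antidiagonal of $H_\Q\oplus H_\Q$.

The cover $\T_d\to\T$ is an isomorphism on $H_1(-;\Q)$. By Lemma \ref{lem:pcover}, so are the induced covers of $X$, $Y$ and $C$. Hence the three kernels for the covers are the preimages of the previous ones, and they coincide too.

(2) The boundary of $W$ is $\T\times S^1$. After a shear we may assume that $\phi$ kills the factor $S^1$. Then $\phi$ extends to the closed manifold $W\cup(\T\times D^2)$. Both $\T\times D^2$ and $\T_d\times D^2$ have signature zero. We conclude by Novikov additivity and by the multiplicativity of the signature in finite covers of closed topological manifolds \cite{schafer}.
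\end{proof}

\begin{proposition}\label{prop:s}
There is a group homomorphism $s_d:\Hcob\to\Z$, trivial on $\mcg$, such that $s_d(M)=\delta_d(W)$ for every filling $W$ of a homology cylinder $M$.
\end{proposition}

\begin{proof}
If $W$ and $W'$ fill $M$, then $-W'$ fills $\overline M$. Lemma \ref{lem:wall} with $C=M$ and $X,Y$ trivial gives $\delta_d(W)=\delta_d(W')$. So $s_d$ is well defined on homology cylinders, and $s_d(\overline M)=-s_d(M)$. Taking $C$ trivial shows that $s_d$ is additive.

A $4$-dimensional homology cobordism $W$ between $M$ and $M'$ is a filling of $M\overline{M'}$. By Lemma \ref{lem:pcover}, the second rational homology of $W$ and of $W_d$ comes from the boundary. Hence $\delta_d(W)=0$ and $s_d(M)=s_d(M')$.

Conjugating $M$ by a mapping class leaves $\widehat M$ unchanged and composes $\phi$ with an automorphism of $H$. This does not change $W_d$. So $s_d$ extends to $\mathcal{IH}\rtimes\mcg$ by the value zero on $\mcg$.
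\end{proof}

\subsection{A commuting family}
Let $\gamma\subset\T$ be an essential simple closed curve and let $S$ be an annular neighborhood of it. Apply Lemma \ref{lem:clasp} to $\gamma$ and to a small unknot $K\subset S\times I$. For $m\geq1$ we set $L_m:=M_{K(m)}$. The same construction makes sense in $\Sigma_{1,1}$, and capping off the boundary sends the resulting cobordism to $L_m$. We use the same letter for both.

The $L_m$ commute with one another, since they can be supported in disjoint parallel annuli. Since $K(m)$ is null-homotopic, the trace of the surgery has fundamental group $\pi$. This gives a homomorphism $\pi_1(L_m)\to\pi$ which is left inverse to both $m_{+,*}$ and $m_{-,*}$. Therefore
\begin{equation}\label{eq:trivial}
L_m\text{ acts trivially on every nilpotent quotient of }\pi .
\end{equation}

\begin{proposition}\label{prop:torus}
The homomorphism $\Sig:=(s_2,s_4,s_8,\dots):\Hcob(\T)\to\prod_{i\geq1}\Z$ maps the abelian subgroup generated by the $L_m$ onto a group of infinite rank.
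\end{proposition}

\begin{proof}
Fill $L_m$ by attaching a $2$-handle to $\T\times D^2$ along $K(m)\subset\T\times I\subset\T\times S^1$. Then $\sign(W)=1$. The cover $W_d$ is $\T_d\times D^2$ with $d^2$ handles attached along null-homologous curves. Modulo the class of $\T_d$, which comes from the boundary, its intersection form is
$$
B=1+m(t+t^{-1}-2)\quad\text{on }\Z[H/dH],\qquad t:=[\gamma].
$$
The eigenvalues of $B$ are the numbers $1-m|1-\xi|^2$ with $\xi^d=1$, each $\xi$ being counted $d$ times. They are non-zero by Lemma \ref{lem:surgery}. Thus
$$
s_d(L_m)=-2d\cdot\#\big\{\xi:\ \xi^d=1,\ m|1-\xi|^2>1\big\}.
$$

For fixed $d$, this equals $-2d(d-1)$ for all large $m$. For fixed $m$, it differs from $-2d(d-1)$ for all large $d$. Given $i$, choose $m$ such that $s_d(L_{m'})=-2d(d-1)$ for all $m'\geq m$ and $d\leq2^i$. Next choose $e$ with $s_e(L_m)\neq-2e(e-1)$, and then $m'>m$ with $s_e(L_{m'})=-2e(e-1)$. The sequence $\Sig(L_m)-\Sig(L_{m'})$ is non-zero and its first $i$ terms vanish. A subgroup of finite rank cannot contain such a sequence for every $i$.
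\end{proof}

\section{Comparison with Morita's traces}\label{sec:Phi}

In this section $n=1$. We show that $\Phi$ is almost trivial on surgeries supported in a suitable pair of pants.

\subsection{The map $\Phi$}
We recall the definition from \cite[\S6, \S8.1]{ms}. Let $\Lie$ be the free Lie algebra on $H_\Q$ and let $\widehat\Lie$ be its degree completion. Let $\h^+=\bigoplus_{k\geq1}\h_k$ be the Lie algebra of derivations of $\Lie$ that raise the degree and kill $\omega\in\Lie_2$.

A \emph{group-like expansion} is a homomorphism $\theta:\pi\to\exp(\widehat\Lie)$ such that $\log\theta(\gamma)$ has degree-one part $[\gamma]$ for all $\gamma$. It is \emph{symplectic} if it sends $\partial\Sigma$ to $\exp(-\omega)$; such expansions exist \cite[Lemma 2.16]{massuyeau}. A group-like expansion turns the action of $M\in\Hcob$ on the nilpotent quotients of $\pi$ into an automorphism $\varrho^\theta(M)$ of $\widehat\Lie$, which fixes $\omega$ when $\theta$ is symplectic. For symplectic $\theta$, and for $M$ acting trivially on $H$, the element $\Phi(M)$ is the class of $\log\varrho^\theta(M)$ in
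$$
\widehat{H_1}(\widehat\h^+)_{\Sp}=\prod_{k\geq1}\big(\h_k/[\h^+,\h^+]_k\big)_{\Sp}.
$$
It does not depend on $\theta$.

We use the description of $\h^+$ by trees, see \cite{gl} or \cite[\S6.3]{ms}. Identify a derivation with an element of $H_\Q\otimes\Lie$ by means of $\omega$. A unitrivalent tree with leaves colored by $H_\Q$ defines the sum, over its leaves, of the color of the leaf tensored with the Lie word read from that leaf. These derivations span $\h^+$, and the Lie bracket is the sum of all gluings of two leaves, weighted by $\omega$.

For $u,v\in\Lie$ of total degree at least $3$, let $\langle u,v\rangle\in\h^+$ be obtained by joining the roots of the corresponding rooted trees. This pairing is symmetric and satisfies
\begin{align}
\langle[u,v],w\rangle&=\langle u,[v,w]\rangle,\label{eq:reroot}\\
[E,\langle u,v\rangle]&=\langle Eu,v\rangle+\langle u,Ev\rangle\quad\text{for }E\in\h^+.\label{eq:action}
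\end{align}
Moreover, if $D=\sum_jh_j\otimes w_j$ belongs to $\h_k$, then
\begin{equation}\label{eq:euler}
\sum_j\langle h_j,w_j\rangle=(k+2)D .
\end{equation}
Indeed, a tree of degree $k$ has $k+2$ leaves, and each of them gives back the tree.

\subsection{Tangential derivations}
Write $\Sigma=P\cup S_1\cup S_2$, where $S_i\simeq\Sigma_{g_i,1}$ with $g_i\geq1$, and $P$ is a pair of pants containing $\partial\Sigma$. Accordingly $H_\Q=V_1\oplus V_2$ and $\omega=\omega_1+\omega_2$. Let $\Lambda\subset\widehat\Lie$ be the closed Lie subalgebra generated by $\omega_1$ and $\omega_2$.

Following the terminology of \cite{at}, call a derivation of $\widehat\Lie$ \emph{tangential} if it equals $\ad v_i$ on $V_i$ for some $v_1,v_2\in\Lambda$. Call an automorphism \emph{tangential} if it equals $\exp(\ad u_i)$ on $V_i$ for some $u_1,u_2\in\Lambda$. Such maps preserve $\Lambda$, so a composite of tangential automorphisms is tangential.

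The tangential automorphisms are exactly the exponentials of the tangential derivations, and in particular they form a group. To see this, let $D$ be tangential. Then $D-\ad v_i$ kills $V_i$ and preserves $\Lambda$. By the Baker--Campbell--Hausdorff formula, $\exp D$ equals $\exp(\ad u_i)$ on $V_i$, where each homogeneous part of $u_i-v_i\in\Lambda$ depends only on lower-degree parts of $v_1$ and $v_2$. Hence $(v_1,v_2)\mapsto(u_1,u_2)$ is bijective.

\begin{lemma}\label{lem:commutator}
Assume that $g_1\geq2$. Every tangential derivation $D\in\h_k$ with $k>2$ belongs to $[\h^+,\h^+]$.
\end{lemma}

\begin{proof}
Choose a symplectic basis $(a_j,b_j)$ of $V_i$. Up to a global sign, the derivation which is $\ad v_i$ on $V_i$ and zero on the other summand is the tensor
$\sum_j(a_j\otimes[b_j,v_i]-b_j\otimes[a_j,v_i])$.
By \eqref{eq:euler} and \eqref{eq:reroot}, $D$ is therefore a multiple of $\langle\omega_1,v_1\rangle+\langle\omega_2,v_2\rangle$. Since $k>2$, the element $v_2$ is a combination of brackets of length at least $2$ in $\omega_1,\omega_2$, and every non-zero such bracket involves $\omega_1$. Applying \eqref{eq:reroot} repeatedly, we get $D=\langle\omega_1,u\rangle$ for some $u\in\Lambda$.

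Now let $(a_j,b_j)_{1\leq j\leq g_1}$ be the basis of $V_1$. For each $j$ choose $j'\neq j$, which is possible as $g_1\geq2$. Let $E_j\in\h_1$ be the tripod colored by $a_j,b_j,a_{j'}$. It sends $b_{j'}$ to $\pm[a_j,b_j]$. It kills $V_2$, hence $\omega_2$, hence also $\omega_1=\omega-\omega_2$. So $E_ju=0$, and \eqref{eq:action} gives
$$
\big[E_j,\langle b_{j'},u\rangle\big]=\pm\big\langle[a_j,b_j],u\big\rangle .
$$
Summing over $j$ with the appropriate signs expresses $D$ as a sum of brackets.
\end{proof}

\begin{proposition}\label{prop:vanish}
Assume that $g_1\geq2$. For every knot $K\subset P\times I$, the element $\Phi(M_K)$ is concentrated in degree $2$.
\end{proposition}

\begin{proof}
Join a base point on $\partial\Sigma$ to $\partial S_1$ and $\partial S_2$ by disjoint arcs $c_1,c_2\subset P$. Then $\pi=\pi_1(S_1)*\pi_1(S_2)$, the group $\pi_1(P)$ is generated by $\partial S_1$ and $\partial S_2$, and the arcs can be chosen so that $\partial\Sigma=\partial S_1\cdot\partial S_2$. Symplectic expansions of $S_1$ and $S_2$ combine into a group-like expansion $\theta_0$ of $\pi$. It sends $\pi_1(P)$ into $\exp(\Lambda)$, and $\partial\Sigma$ to $e^{-\omega_1}e^{-\omega_2}$.

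There is a tangential automorphism $\psi$ sending $e^{-\omega_1}e^{-\omega_2}$ to $e^{-\omega}$. It is built degree by degree: the lowest error term has the form $[u_1,\omega_1]+[u_2,\omega_2]$ with $u_i\in\Lambda$, and it is removed by the tangential automorphism with parameters $\pm(u_1,u_2)$. Thus $\theta:=\psi\circ\theta_0$ is symplectic.

The cobordism $M:=M_K$ is the union of $(S_1\sqcup S_2)\times I$ and a homology cobordism $M_P$ of $P$, by Lemma \ref{lem:surgery}. For $\gamma\in\pi_1(S_i)$ we have
$$
m_{+,*}(\gamma)=y_i\,m_{-,*}(\gamma)\,y_i^{-1},
$$
where the loop $y_i\subset M_P$ consists of $m_+(c_i)$, $m_-(c_i)$ and two vertical segments. By Stallings' theorem for $M_P$, the loop $y_i$ lies in $m_{-,*}(\pi_1(P))$ modulo any term of the lower central series. Hence $\varrho^{\theta_0}(M)$ is tangential, and so is $\varrho^\theta(M)=\psi\,\varrho^{\theta_0}(M)\,\psi^{-1}$. In particular $M$ acts trivially on $H$. The homogeneous parts of $\log\varrho^\theta(M)$ are tangential elements of $\h^+$ of even degree, and Lemma \ref{lem:commutator} applies to those of degree greater than $2$.
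\end{proof}

\section{Abelianization of the group of homology cobordisms}\label{sec:abelian}

Let $\Sigma=\Sigma_{g,n}$ again be any compact connected oriented surface. For $n\leq1$, we denote by $\Hcob[k]$ the $k$-th term of the Johnson filtration. It is the kernel of the action of $\Hcob$ on $\pi/\Gamma_{k+1}\pi$, this being an outer action if $n=0$.

\subsection{Statement of the results}

\begin{theorem}\label{thm:main}
Assume that $b_1(\Sigma)>0$. There is a surjective map $\mathsf J:\cob\to\Z^\infty$ such that:
\begin{enumerate}
\item[(i)] $\mathsf J$ is unchanged by $4$-dimensional homology cobordisms, smooth or topological;
\item[(ii)] $\mathsf J(MM')=\mathsf J(M)+\mathsf J(M')$ for all $M,M'\in\cob$;
\item[(iii)] $\mathsf J$ is zero on $\mcg$;
\item[(iv)] if $n\leq1$, then $\mathsf J(\Hcob[k])$ has infinite rank for every $k\geq1$.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor:main}
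If $b_1(\Sigma)>0$, then $H_1(\Hcob;\Z)$ has a direct summand isomorphic to $\Z^\infty\oplus(\Z/2\Z)^\infty$. In particular, $H_1(\Hcob;\Q)$ has countably infinite dimension.
\end{cor}

Indeed, the epimorphism $H_1(\Hcob;\Z)\to\Z^\infty$ splits. Its kernel contains the summand $(\Z/2\Z)^\infty$ of \cite[Theorem 1.2]{cfk}, which is then a summand of that kernel.

\begin{theorem}\label{thm:kernel}
Let $n=1$ and $g\geq1$, with $g\neq2$. The kernel of the map $\Phi$ in \eqref{eq:Phi} is infinite-dimensional.
\end{theorem}

\begin{theorem}\label{thm:higher}
The space $H_j(G;\Q)$ is infinite-dimensional in the following cases:
\begin{enumerate}
\item[(a)] $G=\Hcob(\Sigma_{g,1})$ and $1\leq j\leq2g-1$;
\item[(b)] $G=\varinjlim_g\Hcob(\Sigma_{g,1})$ and $j\geq1$;
\item[(c)] $G=\Hcob(\Sigma_{1,0})$ or $G=\Hcob(\Sigma_{1,1})$, and $j\geq1$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{thm:main}}
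For $n\geq2$ this is \cite[Theorem 1.3]{cfk}, whose homomorphisms are trivial on $\mcg$. So we assume that $n\leq1$, and hence $g\geq1$.

If $\Sigma$ is not the closed torus, Lemma \ref{lem:heis} or Proposition \ref{prop:closed} provides a marked quotient, and Lemma \ref{lem:admissible} provides an admissible subsurface. By Propositions \ref{prop:D} and \ref{prop:rank}, the image of $\Det$ is a subgroup of infinite rank of the countable free abelian group $\Ideals$. It is therefore isomorphic to $\Z^\infty$, and we take $\mathsf J:=\Det$.

If $\Sigma$ is the closed torus, we take $\mathsf J:=\Sig$. Its image has infinite rank by Proposition \ref{prop:torus}. It is a countable subgroup of $\prod_{i\geq1}\Z$, and all such subgroups are free by Specker's theorem \cite{specker}.

This proves (i)--(iii). The group $\Hcob/\Hcob[k]$ is an extension of $\Sp(2g;\Z)$ by a subgroup of a finitely generated nilpotent group, so it is finitely generated. Hence $\Z^\infty/\mathsf J(\Hcob[k])$ is finitely generated, which implies (iv). \qed

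\subsection{Proof of Theorem \ref{thm:kernel}}
Let $g=1$. By Proposition \ref{prop:torus}, composed with the capping homomorphism $\Hcob(\Sigma_{1,1})\to\Hcob(\T)$, the cobordisms $L_m$ span an infinite-dimensional subspace of $H_1(\Hcob;\Q)$. By \eqref{eq:trivial}, $\Phi$ vanishes on it.

Let $g\geq3$. Decompose $\Sigma$ as in Section \ref{sec:Phi} with $g_1=g-1$ and $g_2=1$, and take the Heisenberg quotient for a prime $\ell>g$. The pair of pants $P$ is admissible by Lemma \ref{lem:admissible}\,(c). By Proposition \ref{prop:rank}, the cobordisms $M_K$ with $K\subset P\times I$ span an infinite-dimensional subspace of $H_1(\Hcob;\Q)$. By Proposition \ref{prop:vanish}, $\Phi$ maps this subspace into a finite-dimensional space. \qed

\subsection{Proof of Theorem \ref{thm:higher}}
Let $\psi$ be a homomorphism from a group $G$ to a $\Q$-vector space $A$. Suppose that $G$ has subgroups $G_1,\dots,G_j$ such that $G_i$ commutes with $G_{i'}$ for $i\neq i'$, and such that each $\psi(G_i)$ has infinite rank. Elements $x_i\in G_i$ define a homomorphism $\Z^j\to G$. The fundamental class of $\Z^j$ is sent to
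$$
\psi(x_1)\wedge\dots\wedge\psi(x_j)\in\wedge^jA=H_j(A;\Q).
$$
Fix $x_1,\dots,x_{j-1}$ with independent images and let $x_j$ vary. This shows that $H_j(G;\Q)$ is infinite-dimensional.

For (a), cut $\Sigma$ into $g$ one-holed tori and $g-1$ pairs of pants, and take an odd prime $\ell>g$. All $2g-1$ pieces are admissible by Lemma \ref{lem:admissible}. Cobordisms supported in different pieces commute, so Proposition \ref{prop:rank} supplies the subgroups $G_i$ for $\psi=\Det$, with $A=\Ideals\otimes\Q$.

For (b), fix $\ell$. By Proposition \ref{prop:stab}, the maps $\Det\otimes\ell^{-2g}$ define a homomorphism from the limit to $\Ideals\otimes\Q$. We use $j$ disjoint one-holed tori in $\Sigma_{j,1}$.

For (c), take $\psi=\Sig$, composed with capping if $n=1$, and let every $G_i$ be the abelian subgroup generated by the $L_m$. \qed

\subsection{Final remarks}
The hypothesis $b_1(\Sigma)>0$ excludes only the sphere and the disk. For these surfaces the topological group $\Hcob$ is trivial \cite{freedman}, so the hypothesis is necessary. The smooth group is the homology cobordism group of homology $3$-spheres, which has a summand $\Z^\infty$ \cite{dhst}. Thus, in the smooth category, $\Hcob(\Sigma)$ maps onto $\Z^\infty$ for every compact connected oriented surface.

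We have not decided whether $\Phi$ is injective in genus $2$. The proof of Lemma \ref{lem:commutator} needs two handles on one side of the pair of pants, and $\Sigma_{2,1}$ has only one on each side. Nor do we know whether the epimorphism $\Hcob\to\Z^\infty$ can be chosen to have a section when $g\geq2$. This would extend Theorem \ref{thm:higher}\,(a) to all degrees. Finally, the homomorphisms of \cite{ms} are finite-type invariants, and our results do not tell whether there are infinitely many independent ones of that kind for $g\geq2$.

\appendix

\section{Values of a rational function}\label{sec:arith}

This appendix proves the arithmetic fact used in Proposition \ref{prop:rank}.

\begin{lemma}\label{lem:arith}
Let $R\in\K(X)$ be a non-constant rational function with no zero and no pole in $\Z$. The principal ideals $(R(m))$, for $m\in\Z$, generate a subgroup of infinite rank in $\Ideals$.
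\end{lemma}

\begin{proof}
Write $R=u/v$, where $u,v\in\Z[\zeta][X]$ are coprime in $\K[X]$. Replacing $R$ by $1/R$ if necessary, we may assume that $v$ is not constant. The ideal of $\Z[\zeta][X]$ generated by $u$ and $v$ contains a non-zero integer $c$.

The product $F\in\Z[X]$ of the Galois conjugates of $v$ is not constant, and $F(0)\neq0$. Infinitely many primes divide some value $F(m)$. Indeed, if $N$ is a product of finitely many primes and $t$ is a large integer, then $F(tNF(0))/F(0)$ is an integer congruent to $1$ modulo $N$ and different from $\pm1$.

Let $p$ be a prime dividing $F(m)$ but not $c$. Some prime ideal above $p$ divides $v(m)$. It does not divide $u(m)$, since it does not divide $c$. So it occurs in $(R(m))$ with a negative exponent. Thus infinitely many prime ideals occur in our subgroup, whereas a subgroup of finite rank involves only finitely many.
\end{proof}

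\end{document}
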